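# Explicit edit codes beyond the Varshamov bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct codes of length $n$ that correct two deletions with redundancy $(11/4+\varepsilon)\log n$, with deterministic polynomial-time encoding and decoding. The best previous leading coefficients were $3$ for existence and $4$ for explicit codes. For every fixed $t\ge2$ we obtain explicit $t$-error-correcting codes with leading coefficient strictly below $2t-1$, the best previously known existence bound. The results hold over every fixed alphabet and for any mixture of insertions, deletions, substitutions and bounded bursts.

## 1. Introduction

Fix an alphabet $\Sigma$ with $|\Sigma|\ge2$ and an integer $b\ge1$. An *edit* replaces a substring of length at most $b$ by a different string of length at most $b$. Either string may be empty. Let $d(x,y)$ be the least number of edits turning $x$ into $y$. A code $\mathcal C\subseteq\Sigma^n$ corrects $t$ edits exactly when its minimum distance exceeds $2t$. Its redundancy is $\log(|\Sigma|^n/|\mathcal C|)$, with logarithms to base two.

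The central problem for fixed $t$ is to determine the coefficient of $\log n$ in the optimal redundancy.

**Previous results.**

- For deletions, Levenshtein [2] showed that the coefficient lies between $t$ and $2t$. Alon, Bourla, Graham, He and Kravitz [3] improved the lower-order term of the upper bound.
- En Gad [4] proved that codes with coefficient $2t-1$ exist, an analogue of Varshamov's bound. His proof is non-constructive, and he left open whether $2t-1$ is optimal.
- The best explicit coefficient is $2t$. It is due to Guruswami and Håstad [5] for two deletions. For general $t$ it is due to Bui, Hagiwara, Vu and Wang [6] and to Gabrys, Singhvi and Yaakobi [7].
- For two bursts of exactly $b$ deletions, Ye, Sun, Yu, Ge and Elishco [1] gave explicit codes with coefficient $5$. They also asked about bursts of unequal lengths.

**New result.** For $t\ge3$, let $\mu_t$ be the least prime greater than $\max\{20t,(2t-2)!\}$. Put
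$$c_2=\frac{11}{4},\qquad c_t=2t-1-\frac1{2t\mu_t}\quad(t\ge3).$$

**Theorem 1.** Fix $\Sigma$, $b$, $t\ge2$ and $\varepsilon>0$. For all large $n$ there is a code in $\Sigma^n$ that corrects $t$ edits and has redundancy at most $(c_t+\varepsilon)\log n$. Construction, encoding and decoding are deterministic and take time polynomial in $n$.

Thus $2t-1$ is not optimal for any $t\ge2$. In the setting of [1], the coefficient falls from $5$ to $11/4+\varepsilon$, and the two bursts may have different lengths or overlap. We do not reach the lower bound $t$. For $t\ge3$ the gain over the existence bound is small, and in all cases the polynomial running time has a very large exponent.

**Idea of the proof.** We cut a string at random markers into about $N=n/L$ blocks of length about $L=n^\lambda$. Confusable pairs are then of two kinds.

If the marker structure is unchanged, the edits act as Hamming errors on the blocks. We handle these with the codes of Dumer [9] and Yekhanin–Dumer [8], which beat Varshamov's bound.

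If the marker structure changes, a flag of $O(1)$ bits forces at least two edits to lie near markers. A string has only about $n^{2t-2}N^2$ such partners. We add a random function of the marker structure to the algebraic syndrome, so that the same check symbols also serve as a random hash for these pairs. A hash with slightly more than $n^{2t-2}N$ values leaves fewer than $N$ collisions. These form bounded clusters, and $O(1)$ further bits separate them.

Linear hashing followed by colouring, and counting linearly independent collisions, are ideas of En Gad [4]. Cutting at markers goes back at least to [10]. We derandomize by seed recycling [6] and a pseudorandom mask as in [11].

## 2. From sketches to codes

A string is *$k$-repeat-free* if its length-$k$ substrings at different positions are distinct. "With high probability" (w.h.p.) means with probability $1-n^{-\Omega(1)}$.

A *$t$-sketch of exponent $c$* provides the following for every constant $\kappa$ and all large $n$. It is a map $s$ on the $\lceil\kappa\log n\rceil$-repeat-free strings of length at most $n$. The map depends on a seed of $O(\log n)$ bits and is computable in polynomial time. It takes $O(n^c)$ values, including a failure symbol $\bot$, and satisfies:

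- for every seed, if $s(x)=s(y)\ne\bot$ and $d(x,y)\le2t$, then $x=y$;
- for every $x$, w.h.p. $s(x)\ne\bot$.

The failure probability can be reduced to $n^{-C}$ for any constant $C$. To do so, take $O(1)$ independent seeds and output the first successful value together with its index.

**Lemma 2.** A $t$-sketch of exponent $c$ gives deterministic polynomial-time codes correcting $t$ edits with redundancy $c\log n+O(\log\log n)$.

*Proof.* Removing the last symbol, or the first, from two strings at distance one leaves strings at distance at most one. Hence $d(uv,u'v)=d(u,u')$. It also follows that one edit changes the suffix of any given length by at most two edits.

Identify $\Sigma$ with a cyclic group and let $k=\lceil3\log n\rceil$. By [12], $O(\log n)$ random bits generate a mask $G\in\{0,1\}^n$ in which any $2k$ coordinates are within statistical distance $n^{-3}$ of uniform. For any $u\in\Sigma^n$, two given length-$k$ substrings of $x=u+G$ agree with probability at most $2n^{-3}$. So $x$ is $k$-repeat-free w.h.p.

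Let $\omega\in\{0,1\}^\sigma$ consist of the seeds of the mask and the sketch. For every $u$, at least half of all $\omega$ are *good*, meaning that $x$ is $k$-repeat-free and $s(x)\ne\bot$.

To encode a message $(u,j)\in\Sigma^n\times[2^{\sigma-1}]$, take the $j$-th good $\omega$ and output $xz$. Here $z$ encodes $(\omega,s(x))$ in a greedily constructed code of distance greater than $4t$. That code has length $O(\log n)$ and redundancy $O(\log\log n)$. The seed carries $\sigma-1$ message bits, so the total redundancy is as claimed. Padding $z$ gives all large block lengths.

If $d(xz,x'z')\le2t$, then $d(z,z')\le4t$, so $z=z'$. Then $d(x,x')\le2t$, so $x=x'$. To decode, enumerate the strings within distance $t$ of the received word and test which one is a codeword. ∎

**Random functions.** Every random function below is $C$-wise independent for a sufficiently large constant $C$, and different functions are independent. For a given input $x$, the analysis involves only polynomially many arguments, each of polynomial length. A random polynomial fingerprint of $O(\log n)$ bits is w.h.p. injective on them. Composing it with a random polynomial of degree less than $C$ over a suitable finite field gives the required function from an $O(\log n)$-bit seed. Sampling the $O(1)$ field elements from bits increases failure probabilities by only a constant factor.

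## 3. Parsing strings

Fix $t\ge1$, $\kappa$, $\lambda\in(0,1)$ and a small $\varepsilon>0$. Set
$$g=\lceil2/\varepsilon\rceil,\quad h_0=2^g,\quad h_1=2(g+1)h_0,\quad K=2th_1,\quad C_0=\lceil2/\lambda\rceil.$$
Let $\eta>0$ be sufficiently small in terms of these constants. Implied constants in exponents $O(\eta)$ do not depend on $\eta$. Take a power of two $L=\Theta(n^\lambda)$, and put $N=n/L$ and $\ell=Ln^\eta$.

For the analysis, fix an input $x$. Let $\mathcal U$ and $\mathcal U^+$ be the balls around $x$ of radii $K$ and $K+10^{C_0}+1$.

Let $k_1$ be a sufficiently large constant multiple of $\log n$. Consider two occurrences of a word of length $k_1$ in strings of $\mathcal U^+$. At some common offset, both contain $\lceil\kappa\log n\rceil$ consecutive symbols inherited intact from $x$. Since $x$ is repeat-free, these are the same symbols of $x$. So every string in $\mathcal U^+$ is $k_1$-repeat-free, and the positions of the two occurrences differ by $O(1)$.

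Put $k=10tk_1$, and let $\mathcal W$ be the set of length-$k$ substrings of strings in $\mathcal U^+$. Give each word of $\mathcal W$ a *position* by choosing one occurrence. Each such word is within $O(1)$ edits of the substring of $x$ at its position. Hence only $(\log n)^{O(1)}$ words have any given position.

### 3.1 Markers, blocks and addresses

Declare each word of $\Sigma^k$ a *marker* with probability $1/L$. A $k_1$-repeat-free string $y$ is covered by overlapping *blocks*:

- The block with *label* $*$ runs from the start of $y$ through the end of its first marker.
- For each marker $w$ in $y$, the block with label $w$ runs from the start of $w$ through the end of the next marker.

If there is no next marker, the block runs to the end of $y$.

Assign every possible label at random to one of $\Theta(Nn^\eta)$ *buckets*. The *address* of a block of $y$ is the bucket of its label, together with the lexicographic rank of that label among the labels of $y$ in that bucket.

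Call $*$ and the markers in $\mathcal W$ the *relevant labels*, and give $*$ position $0$. W.h.p. the following hold.

- **(R1)** Every block of every string in $\mathcal U$ has length at most $\ell$.
- **(R2)** Every interval of $\ell$ positions contains at most $n^{2\eta}$ relevant labels.
- **(R3)** Every interval of $\log^2n$ positions contains fewer than $C_0$ markers of $\mathcal W$.
- **(R4)** Every bucket contains at most $C_1=\lceil2/\eta\rceil+1$ relevant labels.

For (R1), the $C$-th moment inequality shows that $\ell/2$ distinct words include no marker with probability $O(n^{-\eta C/2})$. Take a union bound over $\mathcal U$ and all positions. For (R2), (R3) and (R4), count subsets of $C$, $C_0$ and $C_1$ markers respectively. Up to polylogarithmic factors, the failure probabilities for one interval or bucket are $n^{-\eta C}$, $L^{-C_0}$ and $n^{-\eta C_1}$. We assume (R1)–(R4) from now on.

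**Lemma 3.** Let $y,y'$ be $k_1$-repeat-free strings with the same set of markers and with $d(y,y')\le2t$. Then the distances between their blocks with equal labels sum to at most $d(y,y')$.

*Proof.* Fix a shortest edit sequence from $y$ to $y'$. Every substring of $y$ of length $k/2$ contains a piece of length $k_1$ that is left intact. If this piece lies in a marker $w$, then by repeat-freeness it lies at the same offset in the occurrence of $w$ in $y'$.

Thus each marker moves by at most $2tb$ positions. Two markers starting within $4tb$ of each other share an intact piece, so they keep their relative position. The markers therefore occur in the same order in both strings.

Write $y=y_1wy_2$ and $y'=y_1'wy_2'$. Each edit lies on one side of an intact piece of $w$, so
$$d(y_1w,y_1'w)+d(wy_2,wy_2')\le d(y,y').$$
Apply this at each marker in turn. ∎

### 3.2 A flag that detects one change of structure

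One edit can destroy a marker and create another, so counting markers does not detect every change. We therefore record slightly more than the marker set.

For a nonempty set $A$ of markers, let $\delta_y(A)$ be the least integer $j\ge0$ with this property: some substring of $y$ of length at most $(j+1)k$ contains, for each $w\in A$, a substring within distance $j$ of $w$. This quantity is monotone in $A$, and one edit changes it by at most one.

Whenever $|A|\le C_0$ and $\delta_y(A)\le10^{|A|}$, the string $y$ has the *record*
$$\bigl(A,\ (\delta_y(A'))_{\emptyset\ne A'\subseteq A}\bigr).$$
The records of $y$ can be listed in polynomial time. They determine the markers of $y$, since $w$ occurs in $y$ exactly when $\delta_y(\{w\})=0$.

The *type* of a record is obtained by replacing the words of $A$ by their lexicographic ranks in $A$. There are $O(1)$ types. The *flag* of $y$ lists the parity of the number of records of each type. An edit is *deep* if it changes the set of records, and *regular* otherwise.

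**Lemma 4.** A deep edit between strings of $\mathcal U$ changes the flag. Every word in a changed record belongs to $\mathcal W$ and has position within $O(\log n)$ of the edit.

*Proof.* Call $A$ *affected* if its record appears, disappears or changes. Let $A$ be affected and put $j=10^{|A|}$. Then $\delta(A)\le j+1$ in both strings. So $A\subseteq\mathcal W$, and the positions of its words are within $(j+2)k+O(1)$ of each other.

For some $A'\subseteq A$ the value $\delta(A')$ changes. The edit must meet the substring witnessing the smaller of its two values. Hence all positions of $A$ are within $2(j+2)k+O(1)$ of the edit.

Suppose that $B\ne A$ is also affected and $|B|=|A|$. In both strings, the approximate occurrences of all words of $A\cup B$ fit in a substring of length $(4j+10)k\le10jk$. Thus $\delta(A\cup B)\le10j\le10^{|A\cup B|}$. Also $|A\cup B|<C_0$ by (R3). So $A\cup B$ has a record in both strings, and these records differ at $A'$.

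It follows that there is a unique affected set of maximum size. Its record appears, disappears or changes type, while no other record of that size changes. Hence the flag changes. ∎

### 3.3 Features and locality

The *features* of $y$ are its records and its triples (address, label, block). A triple belongs to the bucket of its label. A record belongs to the bucket of its least word.

Let $\phi(y)$ be the indicator vector of the features of $y$, and let $m(y)$ be its restriction to records. The vector $\phi(y)$ determines $y$: start with the block labelled $*$, and read each next label from the last $k$ symbols of the current block.

The *effect* of an edit $y\to y'$ is the nonzero vector $\phi(y')-\phi(y)$. The edit *touches* the buckets on which its effect is nonzero. Two buckets, possibly equal, are *adjacent* if they contain relevant labels whose positions differ by at most $20\ell$. By (R2) and (R4), each bucket is adjacent to $O(n^{2\eta})$ buckets.

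**Lemma 5.** The following hold for edits between strings of $\mathcal U$.

(a) An effect has $O(1)$ nonzero entries, and the touched buckets are pairwise adjacent.

(b) For a given string and bucket, at most $Ln^{O(\eta)}$ edits touch the bucket. At most $n^{O(\eta)}$ of them are deep.

(c) Consider a sequence of at most $K-d(x,y)$ edits starting at $y$. Let $J$ be a subset of them such that no bucket touched by $J$ is adjacent to a bucket touched by the other edits. Then the edits of $J$ can be performed alone, and each has the same effect as before.

*Proof.* By (R1) and Lemma 4, the labelled blocks and records that an edit removes or adds lie within $2\ell$ of it. They are determined by that neighbourhood, and by (R3) there are $O(1)$ of them. Ranks change only in the buckets of these blocks. So every touched bucket contains a relevant label within $3\ell$ of the edit. Together with (R2), (R4) and Lemma 4, this gives (a) and (b).

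In (c), each edit of $J$ is more than $10\ell$ positions from every edit outside $J$. When those other edits are omitted, it therefore sees the same neighbourhood, and removes and adds the same labelled blocks and records. The omitted edits never touched the buckets concerned, so the ranks are also the same. ∎

## 4. Colouring the collisions of a linear hash

Call a string *admissible* if it is $k_1$-repeat-free, its blocks have length at most $\ell$, and it has at most $C_1$ labels in each bucket. All strings in $\mathcal U$ are admissible.

We use one of two graphs $\Gamma_0$ on the admissible strings.

- **Setting I.** Join distinct strings at distance at most $2t$. Put $s_0=0$.
- **Setting II.** Join strings at distance at most $2t$ that have different sets of records and equal flags. Put $s_0=2$.

By Lemma 4, any edit sequence in $\mathcal U$ realizing an edge contains at least $s_0$ deep edits.

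Let $q$ be an odd prime, and suppose we have a hash that is an $\mathbb F_q$-linear function of $\phi$. All spans below are over $\mathbb F_q$. Let $\Gamma$ consist of the edges of $\Gamma_0$ whose ends have equal hash.

### 4.1 The colour

Let $\mathcal D_j(x)$ be the set of vectors $\pm(\phi(y')-\phi(y))$, where $yy'$ is an edge on a walk in $\Gamma$ from $x$ of length at most $j$. Call $x$ *tame* if

- $\mathcal D_{h_0}(x)=\mathcal D_{h_0+1}(x)$, and
- every feature is in the support of at most $3^g$ of these vectors.

Fix a prime $p>3^g$. For tame $x$, greedily choose a linear functional $\psi$ modulo $p$ that is nonzero on every vector of $\mathcal D_{h_0}(x)$. Process the features in their supports in lexicographic order. Each vector whose last feature is the current one forbids one coefficient, and we take the least allowed coefficient. All other coefficients are zero.

Define the *colour* $\chi(x)=\psi(\phi(x))$. Tameness and colour are computable in polynomial time.

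**Lemma 6.** Tame strings that are adjacent in $\Gamma$ have different colours.

*Proof.* If $x,y$ are adjacent and tame, then $\mathcal D_{h_0}(x)\subseteq\mathcal D_{h_0+1}(y)=\mathcal D_{h_0}(y)$, and symmetrically. So they use the same $\psi$, which is nonzero on $\phi(y)-\phi(x)$. ∎

### 4.2 Traces

A *trace* is a walk in $\Gamma_0$ from $x$ with at most $h_1$ steps. Each step $y\to y'$ is realized by at most $2t$ edits, and we denote the step by its difference $D=\phi(y')-\phi(y)$. All the edits of the trace are partitioned into *clusters*, subject to three conditions.

- **(T1)** Buckets touched by different clusters are not adjacent.
- **(T2)** The buckets touched by a cluster lie within $2K$ adjacency steps of one bucket, its *centre*.
- **(T3)** If a step *meets* a cluster, meaning that it has an edit there, then its difference is nonzero on the buckets of that cluster.

Every walk of at most $h_1$ steps can be made a trace. Use shortest edit sequences, and take as clusters the connected classes of edits touching adjacent buckets. If (T3) failed, Lemma 5(c) would give a shorter edit sequence for that step.

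A trace is *real* if it lies in $\Gamma$. Its *components* are those of the incidence graph between steps and clusters. Lemma 5(c) has two consequences:

- Each component, performed alone, is a trace with the same differences. It is real if the original trace is.
- The restriction of a step to any set of clusters equals $\phi(y')-\phi(y)$ for some $y,y'\in\mathcal U$ with $d(y,y')\le2t$.

A step is *new* if its difference is outside the span of the earlier differences, and *old* otherwise. Different components have disjoint supports, so this status is preserved on passing to a component.

**Lemma 7.** If every component of every real trace has at most $g$ new steps, then $x$ is tame.

*Proof.* Take a walk in $\Gamma$ of length at most $h_0+1$ and pass to the component of its last step. The feature vectors of its strings lie in an affine space of dimension at most $g$. Such a space contains at most $2^g$ zero-one vectors. So the last difference already occurs on a walk of length at most $2^g=h_0$.

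Suppose that $g+1$ independent vectors of $\mathcal D_{h_0}(x)$ share a feature. Walk out to each of them and back. This gives a real trace in which all of them lie in one component, a contradiction. So the vectors containing a given feature span a space of dimension at most $g$. Their entries lie in $\{0,\pm1\}$, so there are at most $3^g$ of them. ∎

The *skeleton* of a trace lists its new steps, with their starting strings, edits, clusters and centres. A skeleton is *real* if the hash vanishes on all its differences.

**Lemma 8.** The number of skeletons with $h$ steps and $v$ clusters is at most
$$n^{\varepsilon/2}N^vL^{(2t-s_0)h}.$$

*Proof.* There are $O((Nn^\eta)^v)$ choices of centres. Given the earlier new steps, the starting string of the next one has at most $2^h$ possibilities, since its feature vector lies in a known affine space of dimension less than $h$. By (T2) and Lemma 5(b), each edit has $Ln^{O(\eta)}$ possibilities, or $n^{O(\eta)}$ if it is deep. The accumulated factor $n^{O(\eta)}$ is at most $n^{\varepsilon/2}$ for small $\eta$. ∎

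A family of steps is a *forest* if each step meets exactly $2t$ clusters and the incidence graph is acyclic. A connected family with $h$ steps and $v$ clusters has *defect*
$$z=(2t-1)h+1-v.$$
This equals the number of independent cycles of the incidence graph, plus the sum over all steps of $2t$ minus the number of clusters met. So $z\ge0$, with equality exactly for forests.

**Lemma 9.** Let $Z$ be a linear combination of $j\ge1$ steps of a forest, with nonzero coefficients. Call a cluster *private* if exactly one of these steps meets it.

(a) There are at least $2t$ private clusters, and at least $4t-2$ if $j\ge2$. On each of them, $Z$ is a nonzero multiple of the effect of one edit.

(b) In Setting II, $m(Z)$ is nonzero on at least two clusters.

*Proof.* The case $j=1$ is immediate. If $j\ge2$, acyclicity gives two steps that each share at most one cluster with the others. This proves (a). For (b), apply the same argument after deleting the incidences that come from regular edits. Each step keeps at least two incidences. ∎

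### 4.3 A first sketch

The next proposition makes En Gad's leading coefficient explicit. We shall apply it to individual blocks.

**Proposition 10.** For every $t\ge1$ and small $\varepsilon>0$, there is a $t$-sketch of exponent $2t-1+2\varepsilon$.

*Proof.* Use Setting I with $\lambda=\varepsilon$ and a prime $q=\Theta(n^{2t-1+2\varepsilon})$. Give each feature a random value in $\mathbb F_q$, and let the hash be the sum of these values. The sketch is the hash together with $\chi$. It is $\bot$ if the input is inadmissible or not tame. By Lemma 6, it suffices to prove that $x$ is tame w.h.p.

A skeleton with $h$ steps is real with probability $q^{-h}$. By Lemma 8, the expected number of real connected skeletons with $h$ steps and defect $z$ is
$$O\bigl(n^{\varepsilon/2-\varepsilon h}N^{1-z}\bigr).\tag{1}$$
So w.h.p. all real connected skeletons have $z=0$ and $h\le g$.

We now show by induction on length that, in every real trace, the new steps form a forest and the following holds.

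**(G)** Each component has at most $g$ new steps, and each old step has all its clusters in one component of the preceding steps.

If the last step is new, then its component has a connected skeleton, by (G) for the prefix. So $z=0$ and $h\le g$.

If the last step is old, its difference is a sum of combinations from earlier components. By Lemma 9, each nonzero combination occupies at least $2t$ clusters. So only one component contributes, and (T3) gives (G).

Lemma 7 completes the proof. ∎

## 5. The main sketch

From now on $t\ge2$, and we work in Setting II.

### 5.1 The algebraic code

Let $q>2t$ be prime.

**Lemma 11.** Let $1\le u\le2t-2$ and $\zeta_1,\dots,\zeta_u\in\mathbb F_q^*$. For any right-hand sides $\sigma_j$, the system
$$\sum_{i=1}^u\zeta_i\alpha_i^j=\sigma_j\qquad(1\le j\le u)$$
has at most $u!$ solutions with distinct coordinates in $\overline{\mathbb F}_q$.

*Proof.* At such a solution, the Jacobian $(j\zeta_i\alpha_i^{j-1})$ is a rescaled Vandermonde matrix, so it is nonsingular. Bézout's theorem bounds the number of nonsingular solutions by the product of the degrees. ∎

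The following construction is from [8, 9]. We include the proof because our $q$ grows with $n$.

**Lemma 12.** Let $\mu>(2t-2)!$ be prime. Put $Q=q^\mu$ and
$$r=1+(2t-2)\mu+\lceil\mu/(2t-1)\rceil.$$
There is an explicit map $\gamma:\mathbb F_Q\to\mathbb F_q^r$ whose values at any $2t$ distinct points are linearly independent.

*Proof.* Split the $\mu$ coordinates of $\mathbb F_Q$ into $\lceil\mu/(2t-1)\rceil$ groups of size at most $2t-1$. Embed each group linearly in $\mathbb F_{q^{2t-1}}$ and take its norm to $\mathbb F_q$. This defines a homogeneous polynomial map $P$ of degree $2t-1$ that vanishes only at $0$. Put
$$\gamma(\alpha)=(1,\alpha,\dots,\alpha^{2t-2},P(\alpha)).$$

Suppose that $\sum_{i=1}^{2t}\zeta_i\gamma(\alpha_i)=0$ is a nontrivial relation. By Vandermonde, every $\zeta_i$ is nonzero. Write $\alpha_i=\alpha_1+v\xi_i$ with $v=\alpha_2-\alpha_1$, so that $\xi_1=0$ and $\xi_2=1$. Then $\sum_i\zeta_i\xi_i^j=0$ for $0\le j\le2t-2$.

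The Frobenius conjugates of $(\xi_3,\dots,\xi_{2t})$ solve the same system. By Lemma 11 there are at most $(2t-2)!<\mu$ of them. Their number divides the prime $\mu$, so all $\xi_i$ lie in $\mathbb F_q$.

For $\xi\in\mathbb F_q$, the expression $P(\alpha_1+v\xi)$ is a polynomial in $\xi$ of degree $2t-1$ with leading coefficient $P(v)\ne0$. The last coordinates of the relation therefore give $\sum_i\zeta_i\xi_i^{2t-1}=0$. This contradicts Vandermonde. ∎

### 5.2 Parameters

For $t=2$, take
$$\lambda=\tfrac14,\quad \mu=3,\quad r=8,\quad r'=3,\quad \tau=1,\quad q=\Theta(n^{1/4+\varepsilon}).$$
For $t\ge3$, take
$$\mu=\mu_t,\quad\lambda=\frac1{2t\mu},\quad r'=(2t-1)\mu-r,\quad\tau=t,\quad q^{(2t-1)\mu}=\Theta(n^{2t-1-\lambda+\varepsilon}).$$
Assume $\varepsilon<\lambda/2$. In both cases $q^{r+r'}=O(n^{c_t+11\varepsilon})$, and
$$q^{r+r'}=\Omega(N^{2t-1}L^{2t-2}n^\varepsilon),\qquad Q\ge Nn^{\Omega(1)},\qquad q\ge L^{2\tau-1}n^{\Omega(1)}.\tag{2}$$

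For $t\ge3$ we also have, with $f=t/(t+1)$,
$$q^{r'}\ge N^fL^{2t-2}n^\varepsilon.\tag{3}$$
Indeed, the exponent of $n$ on the left is at least $1-\frac1{2t-1}-\frac2\mu-\lambda$. The exponent on the right is less than $f+(2t-1)\lambda$. So it suffices that $\frac1{t+1}-\frac1{2t-1}\ge\frac3\mu$, which holds for $t\ge3$ and $\mu\ge20t$.

### 5.3 Definition of the sketch

**Block values.** Let $e$ be the $\tau$-sketch of Proposition 10 for $k_1$-repeat-free strings of length at most $\ell$. By (2), if $\eta$ and the slack in its exponent are small enough, its values fit in $\mathbb F_q$.

Reduce its failure probability so that w.h.p. it succeeds on every block of every string in $\mathcal U$. Add to the definition of admissibility that $e$ succeeds on all blocks.

Let $E(y)$ be the vector indexed by addresses that has entry $e(B)$ at the address of each block $B$ of $y$, and zero elsewhere. It is a linear function of $\phi(y)$. We apply $E$ and $m$ to differences as well as to strings.

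**Random columns.** There are $O(Nn^\eta)\le Qn^{-\Omega(1)}$ possible addresses. Hash them at random to a set of size $\Theta(Q)$ with at most $Q/C_2$ elements, where $C_2$ is a large constant. W.h.p. no value is taken more than $C_2$ times; otherwise the sketch always outputs $\bot$. Appending each address's rank among those with the same value gives an injection $\pi$ from addresses to $\mathbb F_Q$.

Give each address $a$ a random scalar $\theta(a)\in\mathbb F_q^*$, by drawing from $\mathbb F_q$ and replacing $0$ by $1$. Any prescribed values of $(\pi,\theta)$ on a bounded set $S$ of addresses have probability
$$O\bigl((qQ)^{-|S|}\bigr).\tag{4}$$

**The hash.** Let $R$ be a random function from records to $\mathbb F_q^r$. Let $F$ be a random function from features to $\mathbb F_q^{r'}$. The hash is the pair
$$H(y)=\sum_aE(y)_a\,\theta(a)\,\gamma(\pi(a))+\sum_{\text{records }\rho\text{ of }y}R(\rho),\qquad F(y)=\sum_{\text{features }\rho\text{ of }y}F(\rho).$$

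**An extra colour for $t=2$.** For each address $a$ and label $w$, form a graph on the strings on which $e$ succeeds. Join distinct $B,B'$ if
$$d(B,B')\le4,\qquad e(B)=e(B'),\qquad F(a,w,B)=F(a,w,B').$$
We require each block of the input to lie in a component with at most $g$ vertices. Let $\nu$ be the sum, modulo $g$, of the lexicographic ranks of the blocks in their components. For $t\ge3$, put $\nu=0$.

This requirement holds w.h.p. Any string has at most one string within distance one with a given value of $e$. So each $B$ has only $O(\ell^3)$ strings within distance four with the same value of $e$. The expected number of trees with $g$ edges through a given block is therefore $O((\ell^3/q^3)^g)=O(n^{-3})$.

**The sketch** is $(H,F,\text{flag},\chi,\nu)$. It is $\bot$ if the input is inadmissible, is not tame, or fails the preceding requirement. It is computable in polynomial time and takes $O(q^{r+r'})$ values.

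**Lemma 13.** Distinct inputs $x,y$ with $d(x,y)\le2t$ cannot have the same sketch, other than $\bot$.

*Proof.* Suppose that they do. If their records differ, they are adjacent in $\Gamma$, which contradicts Lemma 6.

So they have the same records, and hence the same markers and addresses. By Lemma 3, $E(x)-E(y)$ has at most $2t$ nonzero entries. The $R$-terms cancel in $H(x)-H(y)$, so Lemma 12 gives $E(x)=E(y)$.

For $t\ge3$, the sketch $e$ separates blocks at distance at most $2t$, so $x=y$.

For $t=2$, each changed block must use at least three edits. So exactly one block changes. Since $F(x)=F(y)$, its two versions are adjacent in the graph defining $\nu$. Hence $\nu(x)\ne\nu(y)$, a contradiction. ∎

It remains to show that $x$ is tame w.h.p.

## 6. Tameness for the main sketch

Condition on the parsing and on $e$. The remaining randomness is in $\pi,\theta,R,F$. By Lemma 7, it suffices to prove that w.h.p. every real trace satisfies (G).

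Lemma 3 and the choice of $e$ give two facts.

- **(E1)** A regular edit changes one block by one edit, and changes $E$ at exactly one address. So in Lemma 9, the pair $(m(Z),E(Z))$ is nonzero on every private cluster.
- **(E2)** If $t\ge3$ and $D'$ is a nonzero restriction of a step to a set of clusters, then $(m(D'),E(D'))\ne0$.

The difficulty is that $R$ sees only records, so a new step need not bring fresh randomness to $H$. Call a new step $D$ *free* if $m(D)$ is outside the span of the record parts of the earlier steps. Otherwise call it *bound*.

For a bound step $D$, there is a unique combination $Z$ of earlier free steps with $m(Z)=m(D)$. It is nonzero because $m(D)\ne0$. Define the *residual* of $D$ as
$$\Delta=E(D)-E(Z).$$
In a real trace $H(D-Z)=0$, and the $R$-terms cancel. This gives the *residual equation*
$$\sum_a\Delta_a\,\theta(a)\,\gamma(\pi(a))=0.\tag{5}$$
By Lemma 12, either $\Delta=0$ or $\Delta$ has at least $2t+1$ nonzero entries.

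The new differences are linearly independent, and so are the record parts of the free ones. Hence a skeleton with $h_F$ free steps and $h_B$ bound steps is real with probability at most
$$q^{-(r+r')h_F-r'h_B}\cdot\Pr[\text{all its residual equations hold}].\tag{6}$$
All supports are bounded by Lemma 5(a), so bounded independence suffices here. By (2) and Lemma 8, estimate (1) remains valid for skeletons whose steps are all free.

**Lemma 14.** Let $D$ be a bound step, and suppose that the earlier free steps form a forest.

(a) $D$ meets at least two clusters of every earlier component in which $Z$ has a term. In particular, $D$ lies on a cycle of the incidence graph.

(b) If $\Delta=0$, then $Z$ is a multiple of one free step $D_1$, and $D$ meets the same $2t$ clusters as $D_1$.

*Proof.* For (a), apply Lemma 9(b) to the terms of $Z$ in that component. For (b), (E1) shows that $D$ meets every private cluster of $Z$. Now use Lemma 9(a) and $4t-2>2t$. ∎

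### 6.1 Two edits

Let $t=2$. We show that w.h.p. no real connected skeleton consists of a forest of free steps followed by one bound step $D$. The induction of Proposition 10 then applies, with the additional conclusion that every new step is free.

**Suppose $\Delta\ne0$.** Fix $(\pi,\theta)$ at all but two addresses in the support of $\Delta$. Any four distinct columns of $\gamma$ are independent, so (5) has at most two solutions for the remaining values. By (4), it holds with probability
$$O((qQ)^{-2})=O(q^{-8})=O(q^{-r}).$$
Thus $D$ contributes the same factor to (6) as a free step, and (1) applies. By Lemma 14(a) the defect is positive. So the expected number of such real skeletons is $O(n^{-\varepsilon/2})$.

**Suppose $\Delta=0$.** By Lemma 14(b), the earlier new steps already form a connected forest. By (1), the expected number of real choices for that forest is $O(Nn^{-\varepsilon/2})$.

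Given the forest, there are only $n^{O(\eta)}$ choices for the difference $D$:

- Its starting string and the step $D_1$ have $O(1)$ choices. Also $Z=\pm D_1$, since record parts of steps have entries in $\{0,\pm1\}$.
- It has one edit in each cluster of $D_1$. Each deep edit has $n^{O(\eta)}$ choices, by Lemma 5(b).
- For a regular edit, the equation $E(D)=E(Z)$ specifies the changed block and its new value of $e$. This determines the new block, because $e$ is a $1$-sketch.

Since $D$ is new, $F(D)=0$ has conditional probability $q^{-3}=O(n^{-3\varepsilon}/N)$. The expected number of real skeletons of this kind is therefore $n^{-\Omega(1)}$.

This proves tameness w.h.p. for $t=2$.

### 6.2 Three or more edits

Let $t\ge3$. Now bound steps can occur, and we show that each component has at most one.

Suppose that the residual equations of a skeleton hold with probability $O(Q^{-u})$. Define its *excess* by
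$$X=v-(2t-1)h_F-fh_B-u.$$
We shall specify a valid $u$ in each case, with uniformly bounded implied constants. Put $h=h_F+h_B$. By Lemma 8, (2), (3) and (6), the expected number of real skeletons with given $v,h_F,h_B,u$ is $O(n^{\varepsilon/2-\varepsilon h}N^X)$. So w.h.p. the following holds.

**(★)** No nonempty real skeleton has $X\le0$, and none has both $X\le1$ and $h>g$.

Valid values of $u$ come from Lemma 11. Fix $\theta$, and fix $\pi$ at all but $j\le2t-2$ addresses in the support of a nonzero residual. Then (5) leaves $O(1)$ possibilities for $\pi$ at those $j$ addresses. By (4), this saves a factor $Q^j$ in probability. We call this *solving for* those addresses.

Assume (★). We prove by induction on length that every real trace satisfies (G), and that the skeleton of each component has one of three forms.

- **Plain:** it is a forest of free steps. Here $u=0$ and $X=1$.
- **Type A:** its free steps form a forest, and it has one bound step. This step has $\Delta=0$ and meets the same clusters as a free step. Here $u=0$ and $X=1-f$.
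- **Type B:** its free steps form a forest, and it has one bound step. This step has $\Delta\ne0$ and lies on a cycle, and the defect is $1$. Here $u=2t-2$ and $X=1-f$.

Call types A and B *exceptional*.

Let $D$ be the last step, and pass to its component. The *parts* are the components of the prefix that $D$ meets. A cluster first met by $D$ counts as a plain part with no steps and with $X=1$. There are at most $2t$ parts. Residual equations in different parts involve disjoint sets of addresses, so their values of $u$ add.

**Case 1: $D$ is new and the component has no bound step.** Then $X=1-z$. By (★), $z=0$ and $h\le g$.

**Case 2: $D$ is new and the component has exactly one bound step $D^*$.** Lemma 14 applies to $D^*$.

If its residual is nonzero, take $u=2t-2$. Then $X=2-z-f$. Since $D^*$ lies on a cycle, $z\ge1$, and (★) forces $z=1$. The only cycle passes through $D^*$, and every new step meets $2t$ clusters. So the component has type B.

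If its residual is zero, then $X=2t-z-f$. The step $D^*$ repeats the clusters of a free step. So the free steps are connected and have defect $z-(2t-1)\ge0$. Now (★) forces $z=2t-1$, and the component has type A.

In both subcases $X=1-f$, so $h\le g$.

**Case 3: $D$ is free and at least two parts are exceptional.** Then
$$X\le2(1-f)+(2t-2)-(2t-1)=1-2f<0,$$
contrary to (★).

**Case 4: $D$ is bound and $j\ge1$ parts are exceptional.** Let $j_0$ be the number of plain parts. By Lemma 14(a), some part receives two edits of $D$. So $j+j_0\le2t-1$.

The residual $\Delta$ of $D$ is nonzero on every plain part, for one of two reasons.

- If $Z$ has no term in the part, then $m(D)=0$ there. By (T3) and (E2), $\Delta=E(D)$ is nonzero there.
- If $Z$ has a term in the part, then it has at least $2t$ private clusters there. The step $D$ misses one of them, since it also meets an exceptional part. On that cluster $m(Z)=m(D)=0$, so $\Delta=-E(Z)\ne0$ by (E1).

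Choose one address in the support of $\Delta$ from each plain part. First impose the equations of the exceptional parts. Then solve the equation of $D$ for these $j_0\le2t-2$ addresses. This gives
$$X=j(1-f)-f=\frac{j-t}{t+1},$$
which contradicts (★) if $j\le t$.

If $j>t$, some exceptional part receives exactly one edit of $D$. By Lemma 14(a), $Z$ has no term there. So this edit is regular, and $\Delta$ has exactly one nonzero entry in that part, say at address $a_0$.

Now impose the equations in a different order. First impose those of the other exceptional parts. Next solve the equation of $D$ for $a_0$ and the $j_0$ chosen addresses; here $j_0+1\le t-1$. Finally, if this part has type B, solve its own equation for $2t-2$ addresses other than $a_0$. Its residual has enough nonzero entries, and these addresses do not occur in the equation of $D$.

This increases $u$ by one. Since $j\le2t-1$, we obtain $X=(j-t)/(t+1)-1<0$, again contrary to (★).

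**Case 5: $D$ is old.** By (T3), all its clusters were met earlier. Suppose that it meets at least two parts. Its restriction $D'$ to one of them is nonzero, occupies at most $t$ clusters, and lies in the span of that part's steps. We rule this out for each form.

- For a plain part, it contradicts Lemma 9(a).
- For type A, $(m(D'),E(D'))=(m(Z'),E(Z'))$ for some combination $Z'$ of free steps, because the residual is zero. By Lemma 9(a) and (E1), $Z'=0$. This contradicts (E2).
- For type B, write $D'=\zeta D^*+Z'$, where $D^*$ is the bound step and $Z'$ is a combination of free steps. Both summands are nonzero, since either one alone would occupy at least $2t$ clusters. Now $Z'$ occupies at most $3t<4t-2$ clusters, so it is a multiple of one free step. That step shares at least $t\ge3$ clusters with $D^*$. This gives two independent cycles, contradicting $z=1$.

So $D$ meets only one part. Hence (G) holds and the skeleton is unchanged. This completes the induction, and Lemma 7 shows that $x$ is tame w.h.p.

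### 6.3 Proof of Theorem 1

For every $t\ge2$ and every input, the sketch of Section 5 succeeds w.h.p. By Lemma 13, it is a $t$-sketch of exponent $c_t+11\varepsilon$. Apply Lemma 2 and rescale $\varepsilon$. ∎

## References

1. Z. Ye, Y. Sun, W. Yu, G. Ge and O. Elishco, *Codes correcting two bursts of exactly $b$ deletions*, arXiv:2408.03113.
2. V. I. Levenshtein, *Binary codes capable of correcting deletions, insertions, and reversals*, Soviet Physics Doklady 10 (1966).
3. N. Alon, G. Bourla, B. Graham, X. He and N. Kravitz, *Logarithmically larger deletion codes of all distances*, IEEE Trans. Inf. Theory 70 (2024).
4. E. En Gad, *Polynomially larger deletion codes by linear hashing of substring counts*, arXiv:2609.19493.
5. V. Guruswami and J. Håstad, *Explicit two-deletion codes with redundancy matching the existential bound*, IEEE Trans. Inf. Theory 67 (2021).
6. Q. D. Bui, M. Hagiwara, V. K. Vu and S. Wang, *Seed recycling: explicit codes for mixed synchronization errors matching the leading term of the Gilbert–Varshamov bound*, arXiv:2610.15631.
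7. R. Gabrys, S. Singhvi and E. Yaakobi, *Making every edit count: efficient binary edit correction at the Gilbert–Varshamov bound*, arXiv:2611.04023.
8. S. Yekhanin and I. Dumer, *Long nonbinary codes exceeding the Gilbert–Varshamov bound for any fixed distance*, IEEE Trans. Inf. Theory 50 (2004), arXiv:cs/0406039.
9. I. Dumer, *Nonbinary double-error-correcting codes designed by means of algebraic varieties*, IEEE Trans. Inf. Theory 41 (1995).
10. J. Brakensiek, V. Guruswami and S. Zbarsky, *Efficient low-redundancy codes for correcting multiple deletions*, IEEE Trans. Inf. Theory 64 (2018).
11. K. Cheng, Z. Jin, X. Li and K. Wu, *Deterministic document exchange protocols, and almost optimal binary codes for edit errors*, FOCS 2018.
12. J. Naor and M. Naor, *Small-bias probability spaces: efficient constructions and applications*, SIAM J. Comput. 22 (1993).
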